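\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Riemann's function with an irrational twist]{The spectrum of singularities of Riemann's function with an irrational twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we carry out the multifractal analysis of $R_x(t)=\sum_{n\neq0}n^{-2}e^{i\pi(n^2t+2nx)}$ for irrational $x$, a problem left open by Banica, Eceizabarrena, Nahmod and Vega. We find the H\"older exponent at every point, the spectrum of singularities on $[0,\frac34]$ for every irrational $x$, and the whole spectrum for almost every $x$.
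\end{abstract}
\maketitle

\section{Introduction}

Multifractal analysis describes a function through the Hausdorff dimension of the sets on which its pointwise H\"older exponent takes a given value $h$. This dimension, seen as a function of $h$, is the spectrum of singularities. For many classical functions the exponent at a point depends on how this point is approximated by rationals, so that computing the spectrum becomes a problem about limsup sets. The model case is Riemann's function. Its differentiability was studied by Hardy \cite{Har} and Gerver \cite{Ger}, and Jaffard \cite{Jaf} proved that its spectrum is
\begin{equation}\label{jaffard}
D(h)=\begin{cases}4h-2&\text{if } \frac12\le h\le\frac34,\\ 0&\text{if }h=\frac32,\\ -\infty&\text{otherwise.}\end{cases}
\end{equation}

Riemann's function corresponds to $x=0$ in the family
$$R_x(t)=\sum_{n\neq0}\frac{e^{i\pi(n^2t+2nx)}}{n^2},\qquad t,x\in\R .$$
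These are the time traces of a periodic solution of the free Schr\"odinger equation. They also describe, in a suitable limit, the trajectories of polygonal vortex filaments under the binormal flow \cite{HV,BV,BENV}. Oskolkov and Chakhkiev \cite{OC} studied the differentiability of $R_x$ at rational $t$, and showed that its exponent is $\frac34$ for almost every $(t,x)$. The closest earlier work is that of Banica, Eceizabarrena, Nahmod and Vega \cite{BENV}, whose function is $t\mapsto R_x(2t)$. They proved that \eqref{jaffard} holds for every rational $x$. For irrational $x$ they showed that infinitely many exponents occur, and they left the computation of the spectrum open. To our knowledge, it has not been computed for any irrational $x$.

Part of our argument resembles Daviaud's treatment of random covering by rectangles \cite{Dav}. There, thin rectangles are intersected with a fixed self-similar carpet. They are sorted into classes according to their position relative to the carpet, the Hausdorff content is estimated for each class, and a mass transference principle turns these estimates into lower bounds. A class of rare rectangles may carry the dimension, which produces phase transitions. We show that the small exponents of $R_x$ are governed by rectangles of size $q^{-\mu}\times q^{-\mu/2}$ centred at rational points of the $(t,x)$-plane. As in \cite{Dav}, we then use content estimates and mass transference, with the horizontal line at height $x$ in place of the carpet. If $x$ has irrationality exponent $\sigma$, we obtain for the spectrum $D_x$ of $R_x$
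$$D_x(h)=\max\Big\{6h-\frac72,\ 4h-2-\frac1{2\sigma}\Big\},\qquad \frac12+\frac1{4\sigma}\le h\le\frac34 .$$

A second mechanism appears only when $x$ is irrational. Jacobi's theta function has zeros, and near them $R_x$ is smoother than usual. For instance, $R_x$ is differentiable at a dense set of irrational points. This adds a decreasing part to the spectrum. For almost every $x$, we prove that
$$D_x(h)=1-\frac{h}{2h-\sqrt{(4h-3)(3-2h)}},\qquad \frac34<h\le1 .$$
Here the upper bound resembles the first moment argument of \cite{Dav}, with two competing covering scales, while the lower bound needs a separate Cantor construction.

Several other ideas come from earlier work. Reading the regularity from the growth of the theta function goes back to \cite{Har,HT,Dui,Jaf}. Approximation with restricted denominators was studied in \cite{BF}, and mass transference \cite{BeV} was already applied to $R_x$ in \cite{BENV}. Large values of quadratic Weyl sums in both variables are treated in \cite{BCS}. Lemma \ref{jumps} is a variant of known facts on the condition $\|q_kx\|\to0$ along the convergents of a real number \cite{KL}. The optimisation over growth rates in Section \ref{secright} resembles those of uniform approximation \cite{BL,BCC}.

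Section \ref{secprel} fixes the notation and Section \ref{secmain} states the theorems. Section \ref{sectools} contains the estimates on the theta function and on Hausdorff contents. The theorems are proved in Section \ref{secproofs}.

\section{Preliminaries and notations}\label{secprel}

Throughout, $x$ is irrational. Its irrationality exponent $\sigma\in[2,\infty]$ is the supremum of the $\sigma'$ such that $\|qx\|\le q^{1-\sigma'}$ for infinitely many $q$, where $\|\cdot\|$ is the distance to $\Z$. Fractions $p/q$ are always reduced, with $q\ge1$. The letter $z$ denotes a point of the upper half-plane, and $v=\im z$. The length of an interval $I$ is $|I|$. We write $X\lesssim X'$ when $X\le CX'$ for a constant $C$, and $X\asymp X'$ when $X\lesssim X'\lesssim X$.

\subsection{Recall on geometric measure theory}
The Hausdorff content $\HH^s_\infty(E)$ of $E\subset\R$ is the infimum of $\sum|I_n|^s$ over all coverings of $E$ by intervals. We set $\dim_H\emptyset=-\infty$. Let $0<s\le1$. By Frostman's lemma \cite{Mat}, a bounded open set $E$ carries a compactly supported measure of mass $\gtrsim\HH^s_\infty(E)$ which gives mass at most $|J|^s$ to every interval $J$. Conversely, if a measure $\nu$ is carried by $E$, the Cauchy--Schwarz inequality gives
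\begin{equation}\label{energy}
\HH^s_\infty(E)\ge\nu(E)^2\Big(\iint|t-t'|^{-s}\,d\nu(t)\,d\nu(t')\Big)^{-1}.
\end{equation}

\subsection{H\"older exponents and continued fractions}
The exponent $h_x(t)$ is the supremum of the $\gamma$ for which there is a polynomial $\Pi$ with $|R_x(t')-\Pi(t')|\lesssim|t'-t|^\gamma$ near $t$. The spectrum is
$$D_x(h)=\dim_H\{t: h_x(t)=h\}.$$

For irrational $t$, we denote by $a_k$ its partial quotients and by $p_k/q_k$ its convergents. Recall that $\frac1{2q_{k+1}}\le|q_kt-p_k|\le\frac1{q_{k+1}}$. By Legendre's theorem, every fraction with $|t-p/q|<\frac1{2q^2}$ is a convergent.

\subsection{The odd theta function}
For $\zeta\in\mathbb C$, put
$$\vartheta(z,\zeta)=\sum_{n\in\Z}e^{i\pi(n+\frac12)^2z+2i\pi(n+\frac12)(\zeta+\frac12)},\qquad
\Theta(z,\zeta)=v^{1/4}e^{-\pi(\im\zeta)^2/v}|\vartheta(z,\zeta)| .$$
We use two classical facts \cite[Chapter I]{Mum}. First, $\Theta$ is unchanged when $\zeta$ is translated by $\Z+z\Z$, and
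$$\Theta\Big(\frac{az+b}{cz+d},\frac{\zeta}{cz+d}\Big)=\Theta(z,\zeta)\qquad\text{for }\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(\Z).$$
Second,
\begin{equation}\label{product}
|\vartheta(z,\zeta)|=2e^{-\pi v/4}|\sin\pi\zeta|\prod_{n\ge1}\big|1-e^{2i\pi nz}\big|\,\big|1-e^{2i\pi(nz+\zeta)}\big|\,\big|1-e^{2i\pi(nz-\zeta)}\big| .
\end{equation}

\section{Main results}\label{secmain}

\subsection{Pointwise regularity}
For a fraction $p/q$, set $\Delta(p,q)=\|qx-\frac{pq}2\|$. Since $pq+p+q$ is odd,
$$\tfrac12-\Delta(p,q)=\big\|qx-\tfrac{p+q}2\big\| .$$
Let $t$ be irrational. We denote by $\mu_x(t)\in[2,\infty]$ the supremum of the $\mu$ such that infinitely many fractions satisfy
\begin{equation}\label{rect}
\Big|t-\frac pq\Big|\le q^{-\mu}\qquad\text{and}\qquad\Delta(p,q)\le q^{1-\mu/2}.
\end{equation}
We also set
$$\kappa_x(t)=\liminf_{k\to\infty}\frac{-\log\|q_kx-\frac{p_k+q_k}2\|}{\log q_{k+1}},\qquad
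H(\kappa)=\min\Big\{\frac3{4-2\kappa},\ \frac34+\frac\kappa2\Big\}.$$
The first term of this minimum is the smaller one when $0<\kappa<\frac12$. We say that $t$ is \emph{nodal} if $x=A+Bt$ for some $A,B\in\frac12+\Z$.

\begin{theorem}\label{pointwise}
Let $x$ be irrational. If $t$ is rational, then $h_x(t)=\frac32$. If $t$ is irrational, then
$$h_x(t)=\begin{cases}\frac12+\frac1{2\mu_x(t)}&\text{if }\kappa_x(t)=0,\\[1mm] H(\kappa_x(t))&\text{if }\kappa_x(t)>0,\end{cases}$$
and the second case occurs only when $\mu_x(t)=2$. Moreover, $\kappa_x(t)=1$ if $t$ is nodal, and $\kappa_x(t)\le1-\frac1\sigma$ otherwise.
\end{theorem}

\subsection{The spectrum of singularities}

\begin{theorem}\label{left}
Let $x$ be irrational, with irrationality exponent $\sigma\in[2,\infty]$. Then $D_x(h)=-\infty$ for $h<\frac12+\frac1{4\sigma}$, and
$$D_x(h)=\max\Big\{6h-\frac72,\ 4h-2-\frac1{2\sigma}\Big\}\qquad\text{for }\ \frac12+\frac1{4\sigma}\le h\le\frac34 .$$
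\end{theorem}

\begin{theorem}\label{right}
For Lebesgue-almost every $x$, the following holds for all $h$:
$$D_x(h)=\begin{cases}6h-\frac72&\text{if }\frac58\le h\le\frac34,\\[1mm]
1-\dfrac{h}{2h-\sqrt{(4h-3)(3-2h)}}&\text{if }\frac34<h\le1,\\[3mm]
0&\text{if }h\in\{\frac54,\frac32\},\\ -\infty&\text{otherwise.}\end{cases}$$
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(1)] Nodal points are irrational and dense, and their exponent is $\frac54$. So $R_x$ is differentiable at a dense set of irrational points. By \cite{BENV}, this never happens for rational $x$.
\item[(2)] If $2<\sigma<\infty$, the spectrum has a convex corner at $h=\frac34-\frac1{4\sigma}$. The Frisch--Parisi formalism expresses the spectrum as a Legendre transform, which is concave. It therefore fails for these $x$, already on the increasing part.
\item[(3)] One case remains open. For $x$ in the null set excluded from Theorem \ref{right}, the level sets with $\frac34<h\le\frac54$ are described by Theorem \ref{pointwise}, but we do not compute their dimension.
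\end{itemize}
\end{remark}

\section{Some preliminaries to the proofs}\label{sectools}

\subsection{Estimates for the theta function}
Put
$$\theta(z)=\sum_{n\in\Z}e^{i\pi(n^2z+2nx)},\qquad Z(z)=\min_{A,B\in\frac12+\Z}|x-A-Bz| .$$
Given a fraction $p/q$, write $Y=v/|qz-p|^2$ and $\Delta=\Delta(p,q)$. If $v\le1$, Dirichlet's theorem provides a fraction with $q\le v^{-1/2}$ and $|q\operatorname{Re}z-p|\le v^{1/2}$, and hence with $Y\ge\frac12$.

\begin{lemma}\label{theta}
If $Y\ge\frac12$, then, with absolute constants,
\begin{gather}
|\theta(z)|\asymp|qz-p|^{-1/2}\,e^{-\pi Y\Delta^2}\min\Big\{1,\frac{Z(z)}{|qz-p|}\Big\},\label{th1}\\
Z(z)\ge Y\big(\tfrac12-\Delta\big)|qz-p| .\label{th2}
\end{gather}
\end{lemma}

\begin{proof}
Comparing the two series gives $v^{1/4}|\theta(z)|=\Theta(z,x-\frac{1+z}2)$. Let $z'$ be the image of $z$ under an element of $SL_2(\Z)$ with bottom row $(q,-p)$, so that $\im z'=Y$. For all $A,B\in\frac12+\Z$,
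$$v^{1/4}|\theta(z)|=\Theta(z',\zeta),\qquad \zeta=\frac{x-A-Bz}{qz-p},\qquad \im\zeta=-Y(qx-Aq-Bp).$$
As $(A,B)$ varies, $\zeta$ runs through a coset of $\Z+z'\Z$, and $Aq+Bp$ runs through $\frac{p+q}2+\Z$. This proves \eqref{th2}.

Choose $(A,B)$ with $|\im\zeta|=Y(\frac12-\Delta)\le Y/2$. The infinite product in \eqref{product}, taken at $(z',\zeta)$, is then $\asymp1$. Moreover,
$$|\sin\pi\zeta|\asymp e^{\pi|\im\zeta|}\min\{1,\operatorname{dist}(\zeta,\Z)\}.$$
The points of $\Z+z'\Z$ outside $\Z$ are at distance at least $\frac14$ from $\zeta$. So the last minimum is $\asymp\min\{1,Z(z)/|qz-p|\}$. The exponential factors combine into $e^{-\pi Y\Delta^2}$, and $(Y/v)^{1/4}=|qz-p|^{-1/2}$.
\end{proof}

\begin{lemma}\label{quiet}
Suppose that $\Delta(p,q)\ge\Delta_0>0$, $v\le1$ and $|qz-p|\le\ell$. Then, with a constant depending only on $\Delta_0$,
$$v|\theta(z)|\lesssim\ell^{1/2}\min\{\ell,Z(z)\}.$$
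\end{lemma}

\begin{proof}
If $Y\ge\frac12$, write $v=Y|qz-p|^2$ and use \eqref{th1}, noting that $Ye^{-\pi Y\Delta_0^2}$ is bounded.

Otherwise $v\le\ell^2$. Choose a fraction $p'/q'$ with $Y'\ge\frac12$. It differs from $p/q$, so
$$\ell\,|q'z-p'|\ge\big|\im\big((q'z-p')(q\bar z-p)\big)\big|\ge v .$$
Then \eqref{th1} gives $v|\theta(z)|\lesssim v^{1/2}\ell^{1/2}\le\ell^{3/2}$.

For the other bound, note that $v|q'z-p'|^{-3/2}=v^{1/4}Y'^{3/4}$. If $\Delta'\ge\frac14$, then \eqref{th1} gives $v|\theta(z)|\lesssim v^{1/4}Y'^{3/4}e^{-\pi Y'/16}Z(z)$. If $\Delta'<\frac14$, then $1\le4Z(z)/(Y'|q'z-p'|)$ by \eqref{th2}, so $v|\theta(z)|\lesssim v^{1/4}Y'^{-1/4}Z(z)$. In both cases $v|\theta(z)|\lesssim\ell^{1/2}Z(z)$.
\end{proof}

\subsection{Results regarding nodal lines}
A \emph{nodal line} is a line $L=\{(t',x'):x'=A+Bt'\}$ with $A,B\in\frac12+\Z$. We write $B(L)=B$ and $t(L)=(x-A)/B$. A \emph{node} is a point $P=(p/q,m/q)$ with $m\in\frac{p+q}2+\Z$. We write $t(P)=p/q$, $q(P)=q$ and $\xi(P)=qx-m$.

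Each nodal line contains exactly one node above each fraction. The slopes of the nodal lines through $P$ form an arithmetic progression of difference $q(P)$. If $P\in L$, then
\begin{equation}\label{gap}
t(L)-t(P)=\frac{\xi(P)}{q(P)B(L)} .
\end{equation}

Let $t$ be irrational. Since $p_kq_{k-1}-p_{k-1}q_k=\pm1$, any two nodes $P,P'$ above $p_k/q_k$ and $p_{k-1}/q_{k-1}$ lie on a nodal line. For this line, direct computation gives
\begin{equation}\label{pair}
\begin{split}
|x-A-Bz|&=\big|\xi(P)(q_{k-1}z-p_{k-1})-\xi(P')(q_kz-p_k)\big|,\\
|B|&=\big|\xi(P)q_{k-1}-\xi(P')q_k\big| .
\end{split}
\end{equation}
Let $N_k$ be the node above $p_k/q_k$ which minimises $|\xi|$, and put $\xi_k=\xi(N_k)$. Thus $|\xi_k|=\|q_kx-\frac{p_k+q_k}2\|$. Let $B_k$ be the slope of the line through $N_{k-1}$ and $N_k$. We call $k$ a \emph{jump} if $N_{k+1}$ is not on this line.

\begin{lemma}\label{jumps}
\begin{itemize}
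\item[(1)] One has $\max\{|\xi_{k-1}|,|\xi_k|\}\ge\frac1{4q_k}$. Hence $\kappa_x(t)\le1$. If $t$ is nodal, then $\kappa_x(t)=1$.
\item[(2)] If $\xi_k\to0$ and $t$ is not nodal, there are infinitely many jumps, and every large jump satisfies
$$a_{k+1}|\xi_k|\ge\tfrac12,\qquad \tfrac12q_{k+1}|\xi_k|\le|B_{k+1}|\le2q_{k+1}|\xi_k| .$$
\item[(3)] Let $k<i<k'$ and $0<\kappa\le1$. Suppose that $|\xi_k|\lesssim q_{k+1}^{-\kappa}$, that $|\xi_{k'}|\lesssim q_{k'+1}^{-\kappa}$, and that some nodal line through $N_{k'}$ has slope $|B|\lesssim q_{k+1}|\xi_k|$. Then $|\xi_i|\lesssim q_{i+1}^{-\kappa}$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The inequality follows from \eqref{pair} and $|B_k|\ge\frac12$. If $x=A+Bt$, then $|\xi_k|=|B||q_kt-p_k|\asymp1/q_{k+1}$ for large $k$.

(2) If there are finitely many jumps, then $\xi_k=q_k(x-A-Bt)+B(q_kt-p_k)$ for fixed $A,B$ and all large $k$. This forces $x=A+Bt$. At a jump, $a_{k+1}\xi_k+\xi_{k-1}-\xi_{k+1}$ is a nonzero integer, which gives the first inequality. The others follow from $|B_{k+1}|=|q_{k+1}\xi_k-q_k\xi_{k+1}|$.

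(3) The fraction $p_{k'}/q_{k'}$ lies between $p_i/q_i$ and $p_{i+1}/q_{i+1}$. Using the node of the given line above $p_i/q_i$, we get
$$|\xi_i|\le\Big|\frac{q_i}{q_{k'}}\xi_{k'}+B\Big(q_i\frac{p_{k'}}{q_{k'}}-p_i\Big)\Big|\le|\xi_{k'}|+\frac{|B|}{q_{i+1}}\lesssim q_{i+1}^{-\kappa}.\qedhere$$
\end{proof}

The next lemma builds points with a prescribed value of $\kappa_x$.

\begin{lemma}\label{realise}
Let $L_j$ be nodal lines and $P_j\in L_j\cap L_{j+1}$ be nodes. Suppose that each gap in the sequence $t(L_1),t(P_1),t(L_2),t(P_2),\dots$ is at most a quarter of the previous one. Suppose also that $\xi(P_j)\to0$, that $|B(L_{j+1})|\ge\frac12q(P_j)$, and that
$$\frac{\log|\xi(P_j)|}{\log|\xi(P_j)/B(L_{j+1})|}\to\kappa\in(0,1).$$
Then the limit $t$ of the sequence is irrational and $\kappa_x(t)=\kappa$.
\end{lemma}

\begin{proof}
By \eqref{gap},
$$|t-t(P_j)|\asymp\frac{|\xi(P_j)|}{q(P_j)|B(L_{j+1})|}=o\big(q(P_j)^{-2}\big),$$
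and these distances decrease strictly. So $t$ is irrational. By Legendre's theorem, $P_j=N_{k_j}$ for large $j$, with $k_j$ increasing, and $q_{k_j+1}\asymp|B(L_{j+1})/\xi(P_j)|$. Hence $|\xi_{k_j}|=q_{k_j+1}^{-\kappa+o(1)}$. The indices between $k_j$ and $k_{j+1}$ are controlled by Lemma \ref{jumps}(3), applied to $L_{j+1}$ with any exponent smaller than $\kappa$.
\end{proof}

\subsection{Recall on mass transference}
We need the following form of the transference principle for open sets; compare \cite{Fal,KR,Dav2}. We include a proof because the exponent varies with $n$.

\begin{proposition}\label{mtp}
Let $U_n\subset\R$ be open, $s_n\in(0,1]$ and $c_n>0$. Assume that $s_n\to s$ and that $\HH^{s_n}_\infty(U_n\cap I)\ge c_n|I|$ for every interval $I\subset[0,1]$. Then $\bigcap_nU_n$ carries a probability measure which vanishes on every set of Hausdorff dimension less than $s$.
\end{proposition}

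\begin{proof}
Let $\nu_0$ be the Lebesgue measure on $[0,1]$. Suppose that $\nu_{n-1}$ has a density bounded by $M$, and that its support is a finite union of closed dyadic intervals. Let $\ell_n$ be a very small power of $\frac12$.

Let $I$ be a dyadic interval of length $\ell_n$ in the support. By Frostman's lemma, we can replace $\nu_{n-1}|_I$ by a measure of the same mass, compactly supported in $U_n\cap\mathring I$, which gives mass $\lesssim Mc_n^{-1}|J|^{s_n}$ to every interval $J$. We then spread this measure uniformly on much shorter dyadic intervals, so that its support stays in $U_n\cap\mathring I$.

This defines $\nu_n$. For $|J|\le\ell_n$ one has $\nu_n(J)\le C_n|J|^{s_n}$, where $C_n$ does not depend on $\ell_n$. We choose $\ell_n<\ell_{n-1}$ with $C_n\le\ell_n^{-1/n}$.

The weak limit $\nu$ of the $\nu_n$ is carried by $\bigcap U_n$. The steps after the $n$-th do not change the mass of dyadic intervals of length $\ell_{n+1}$. So $\nu(J)\le5|J|^{s_n-1/n}$ whenever $\ell_{n+1}\le|J|\le\ell_n$, which proves the claim.
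\end{proof}

\subsection{Content estimates}
For finite $\mu\in(2,2\sigma]$, put
$$g(\mu)=\max\Big\{2-\frac\mu2,\ 1-\frac\mu{2\sigma}\Big\},\qquad d(\mu)=\frac{1+g(\mu)}\mu .$$
The function $d$ is continuous and strictly decreasing, with values in $(0,1)$. Let $\mathcal Q_\mu$ be the set of even $q$ with $\|qx\|\le q^{1-\mu/2}$, and let
$$U_{\mu,n}=\bigcup_{q\in\mathcal Q_\mu,\ q\ge n}\ \bigcup_{\gcd(p,q)=1}\Big(\frac pq-q^{-\mu},\ \frac pq+q^{-\mu}\Big).$$
Every point of $U_{\mu,n}$ satisfies \eqref{rect} for a fraction with $q\ge n$.

\begin{proposition}\label{content}
Let $2<\mu<2\sigma$ and $0<s<d(\mu)$. Then $\HH^s_\infty(U_{\mu,n}\cap I)\gtrsim|I|^s$, uniformly in $n$ and in the interval $I\subset[0,1]$.
\end{proposition}

\begin{proof}
There are two classes of denominators. The first is always present: by the pigeonhole principle, $\#(\mathcal Q_\mu\cap[1,Q])\gtrsim Q^{2-\mu/2}$ for large $Q$ when $\mu<4$. The second occurs only at rare scales. Let $\mu/2<\sigma'<\sigma$, let $q_*$ be large with $\|q_*x\|\le q_*^{1-\sigma'}$, and put $Q=q_*^{2\sigma'/\mu}$. Then all multiples of $2q_*$ up to $Q$ belong to $\mathcal Q_\mu$, and there are $\asymp Q^{1-\mu/(2\sigma')}$ of them.

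Fix $0<g'<g(\mu)$ with $s\mu<1+g'$. By the above, there are arbitrarily large $Q$ such that $\mathcal Q=\mathcal Q_\mu\cap[Q,2Q)$ has at least $Q^{g'}$ elements. Put
$$\rho=(2Q)^{-\mu},\qquad M=\sum_{q\in\mathcal Q}\varphi(q)\gtrsim\frac{Q\,\#\mathcal Q}{\log Q},$$
where $\varphi$ is Euler's function. Let $\nu$ give mass $1/M$, uniformly, to each interval of radius $\rho$ centred at a fraction with denominator in $\mathcal Q$.

By M\"obius inversion, an interval $J$ contains $\varphi(q)|J|+O(q^{1/4})$ fractions of denominator $q$. So $\nu(J)\asymp|J|$ when $|J|\ge Q^{-1/2}$.

For fixed $q,q'$, the inequality $0<|pq'-p'q|\le X$ has at most $2X$ solutions with $0\le p<q$. Distinct fractions give $pq'-p'q\ne0$. Hence, for $0<r\le1$,
$$(\nu\times\nu)\{(t,t')\in[0,1]^2:|t-t'|\le r\}\lesssim\frac1M\min\Big\{1,\frac r\rho\Big\}+r\log^2Q .$$
Treating separately the distances above and below $Q^{-1/2}$, we obtain
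$$\iint_{I\times I}\frac{d\nu(t)\,d\nu(t')}{|t-t'|^{s}}\lesssim|I|^{2-s}+\frac{\rho^{-s}}M+Q^{-(1-s)/2}\log^2Q .$$
The last two terms tend to $0$ as $Q\to\infty$. We conclude by \eqref{energy}.
\end{proof}

\section{Proof of Theorems \ref{pointwise}, \ref{left} and \ref{right}}\label{secproofs}

\subsection{Proof of Theorem \ref{pointwise}}
Write $\rho=|z-t|$. Let $\beta(t)$ be the supremum of the $\beta$ such that $v|\theta(z)|\lesssim\rho^\beta$ as $z\to t$. The trivial bound $|\theta(z)|\lesssim v^{-1/2}$ gives $\beta(t)\ge\frac12$. We compute $\beta(t)$ in Steps 1 to 4, and show in Step 5 that $h_x(t)=\beta(t)$.

\medskip\noindent\textbf{Step 1: rational points.}
Let $t=p/q$. Then $0<\Delta<\frac12$, since $x$ is irrational. Lemma \ref{quiet} with $\ell=q\rho$ gives $v|\theta(z)|\lesssim\rho^{3/2}$. On the circle $Y=1$, Lemma \ref{theta} gives $v|\theta(z)|\asymp\rho^{3/2}$. So $\beta(t)=\frac32$.

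In Steps 2 to 4, $t$ is irrational.

\medskip\noindent\textbf{Step 2: the role of $\mu_x(t)$.}
Let $\mu>\mu_x(t)$ and $\epsilon=\frac1{2\mu}<\frac14$. Every fraction satisfies $|t-p/q|+(\Delta/q)^2\gtrsim q^{-\mu}$. Given $z$, choose $p/q$ with $Y\ge\frac12$, and put $w=|z-p/q|\ge v$ and $\delta=\Delta/q$. Then
$$q^{-1/2}\lesssim\rho^\epsilon+w^\epsilon+\delta^{2\epsilon},\qquad Y\Delta^2=\frac{v\delta^2}{w^2}.$$
Both $w^\epsilon$ and $\delta^{2\epsilon}e^{-\pi v\delta^2/w^2}$ are $\lesssim(w^2/v)^\epsilon$. So \eqref{th1} gives
$$v|\theta(z)|\lesssim vw^{-1/2}\rho^\epsilon+v^{1-\epsilon}w^{2\epsilon-1/2}\le2\rho^{1/2+\epsilon}.$$
Hence $\beta(t)\ge\frac12+\frac1{2\mu_x(t)}$.

Conversely, let $2<\mu<\mu_x(t)$, let $p/q$ satisfy \eqref{rect} with $q$ large, and take $z=p/q+iq^{-\mu}$. Then $Y\ge1$, $Y\Delta^2\le1$, $\Delta\le\frac14$ and $\rho\le2v$. Lemma \ref{theta} gives $v|\theta(z)|\asymp(v/q)^{1/2}=v^{\frac12+\frac1{2\mu}}$. Thus $\beta(t)=\frac12+\frac1{2\mu_x(t)}$ whenever $\mu_x(t)>2$.

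\medskip\noindent\textbf{Step 3: if $\kappa_x(t)>0$, then $\beta(t)\ge H(\kappa_x(t))$.}
Let $0<\kappa<\kappa_x(t)$, so that $|\xi_k|\lesssim q_{k+1}^{-\kappa}$ and $\kappa<1$. Given $z$ close to $t$, choose $k$ with $q_{k+1}^{-2}\le\rho<q_k^{-2}$, and put $\ell=q_k\rho+1/q_{k+1}$. Then $|q_kz-p_k|\le\ell\le2\rho^{1/2}$. We claim that
$$Z(z)\lesssim\ell^{\kappa-1}\rho .$$

If $\rho\le1/(q_kq_{k+1})$, then $\ell\asymp1/q_{k+1}$. Applying \eqref{pair} to $N_{k+1}$ and $N_k$ gives
$$Z(z)\le|\xi_{k+1}|\,\ell+2|\xi_k|\,q_{k+1}\rho\lesssim q_{k+1}^{1-\kappa}\rho .$$
Otherwise $\ell\asymp q_k\rho$ and $1/q_{k+1}\le\ell\le2/q_k$. Applying \eqref{pair} to $N_k$ and $N_{k-1}$ gives
$$Z(z)\le\frac{2|\xi_k|}{q_k}+|\xi_{k-1}|\,\ell\lesssim\frac{\ell^\kappa}{q_k}+q_k^{-\kappa}\ell\lesssim\frac{\ell^\kappa}{q_k}.$$
This proves the claim.

For large $k$ one has $\Delta(p_k,q_k)\ge\frac14$, so Lemma \ref{quiet} yields
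$$v|\theta(z)|\lesssim\ell^{3/2}\min\{1,\ell^{\kappa-2}\rho\}.$$
If $\kappa\le\frac12$, we use $\min\{1,X\}\le X^{3/(4-2\kappa)}$ and get $v|\theta(z)|\lesssim\rho^{3/(4-2\kappa)}$. If $\kappa\ge\frac12$, we get $v|\theta(z)|\lesssim\ell^{\kappa-1/2}\rho\lesssim\rho^{3/4+\kappa/2}$.

\medskip\noindent\textbf{Step 4: if $\frac34<\beta<\beta(t)$, then $\beta\le H(\kappa_x(t))$.}
Take $z=p_k/q_k+iq_k^{-2}$, so that $\rho\le2q_k^{-2}$. At this point the first expression in \eqref{pair} equals
$$\frac1{q_k}\Big|\xi(P)\Big(\frac{q_{k-1}}{q_k}\pm i\Big)-\xi(P')\Big| .$$
Minimising over $P$ and $P'$ gives $q_kZ(z)\asymp\max\{|\xi_{k-1}|,|\xi_k|\}$. Lemma \ref{theta} then shows that
$$\max\{|\xi_{k-1}|,|\xi_k|\}\lesssim q_k^{3/2-2\beta}.$$
So $\xi_k\to0$ and $\kappa_x(t)\ge2\beta-\frac32$. In particular, $\beta\le\frac54$.

It remains to show that $\kappa_x(t)\ge2-\frac3{2\beta}$. This is clear if $t$ is nodal. Otherwise, let $k$ be a large jump and put $j=\lceil1/(4|\xi_k|)\rceil$. By Lemma \ref{jumps}(2), $j\le a_{k+1}$. Let
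$$\frac pq=\frac{p_{k+1}+jp_k}{q_{k+1}+jq_k},\qquad z=\frac pq+\frac i{q^2}.$$
Then $q\asymp q_{k+1}$ and $\rho\lesssim1/(|\xi_k|q_{k+1}^2)$. Moreover, $\frac12-\Delta(p,q)=\|\xi_{k+1}+j\xi_k\|=\frac14+o(1)$. Lemma \ref{theta} gives $v|\theta(z)|\asymp q_{k+1}^{-3/2}$. Comparing with $\rho^\beta$, we find
$$|\xi_k|\lesssim q_{k+1}^{-(2-\frac3{2\beta})}.$$
If $k<k'$ are consecutive jumps, the line through $N_k$ and $N_{k+1}$ contains $N_{k'}$. So parts (2) and (3) of Lemma \ref{jumps} extend this bound to all large indices.

\medskip
Steps 2 to 4 show that $\beta(t)$ is given by the formulas of the theorem, and that $\kappa_x(t)>0$ forces $\mu_x(t)=2$.

Let us also check the last assertion. The nodal case is Lemma \ref{jumps}(1). If $t$ is not nodal and $0<\kappa<\kappa_x(t)$, every large jump satisfies $|\xi_k|\le q_{k+1}^{-\kappa}\le(2|\xi_k|/q_k)^\kappa$. Hence $\|2q_kx\|\le2|\xi_k|\lesssim q_k^{-\kappa/(1-\kappa)}$, and so $\sigma\ge1/(1-\kappa)$.

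\medskip\noindent\textbf{Step 5: $h_x(t)=\beta(t)$.}
The series $R_x$ extends to the upper half-plane as the Poisson integral of its boundary values, and $R_x'=i\pi(\theta-1)$.

Let $0<\beta<\beta(t)$ and $|t'-t|=r$. We integrate $\theta$ along the path $t\to t+ir\to t'+ir\to t'$. On this path $|\theta(z)|\lesssim\min\{v^{-1/2},r^\beta/v\}$. Therefore
$$|R_x(t')-R_x(t)+i\pi(t'-t)|\lesssim r^\beta\log(1/r),$$
and $h_x(t)\ge\beta(t)$.

Suppose now that $\beta(t)<\gamma<\min\{2,h_x(t)\}$. The derivative of the Poisson kernel at height $v$ is $O(v/(v+|u|)^3)$. Subtracting the approximating polynomial in the Poisson integral, we find a constant $c$ such that
$$v|\theta(z)-c|\lesssim\rho^\gamma .$$
If $\beta(t)<1$, we may take $\gamma<1$. Then $v|\theta(z)|\lesssim\rho^\gamma$, a contradiction.

If $\beta(t)\ge1$, then $\theta(t+iv)\to c$ as $v\to0$, and we reach the same contradiction once we know that $c=0$. This is clear when $\beta(t)>1$. When $\beta(t)=1$, the point $t$ is irrational and $\kappa_x(t)=\frac12$, so $t$ is not nodal. Let $k$ be a large jump and $z=t+i/(q_kq_{k+1})$. For the fraction $p_k/q_k$ one has $\Delta\ge\frac14$ and $Y\gtrsim a_{k+1}\gtrsim q_{k+1}^{1/3}$. Then \eqref{th1} shows that $\theta(z)\to0$ along these points. \qed

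\subsection{Proof of Theorem \ref{left}}
Let $t$ be an irrational, non-nodal point with irrationality exponent $2$. Then $\mu_x(t)=2$. Also $\kappa_x(t)=0$, since otherwise $a_{k+1}$ would exceed a fixed power of $q_{k+1}$ at every large jump. So $h_x=\frac34$ almost everywhere.

For $h<\frac34$, Theorem \ref{pointwise} identifies the level set with $\{t:\mu_x(t)=\mu\}$, where $1/\mu=2h-1$. The formula to be proved then reads $D_x(h)=d(\mu)$ for $2<\mu\le2\sigma$, with $d(\infty)=0$.

\subsubsection{Proof of the upper bound}
Let $\mu>2$ be finite, and let $E_\mu$ be the set of irrational $t$ for which \eqref{rect} has infinitely many solutions. A denominator $q\in[Q,2Q)$ occurring in \eqref{rect} satisfies $\|2qx\|\le2Q^{1-\mu/2}$. So $E_\mu=\emptyset$ if $\mu>2\sigma$.

Let $\mu\le2\sigma$. Consider the points $(n,m)\in\Z^2$ with $|n|\le4Q$ and $|nx-m|\le2Q^{1-\mu/2}$. If they span the plane, their number is bounded by a constant times the area of this parallelogram, so it is $\lesssim Q^{2-\mu/2}$. Otherwise they are the multiples $j(n_*,m_*)$, $|j|\le J$, of one vector with $n_*\ge1$. For every $\sigma'>\sigma$ we then have
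$$Jn_*\le4Q,\qquad Jn_*^{1-\sigma'}\lesssim Q^{1-\mu/2},$$
whence $J\lesssim Q^{1-\mu/(2\sigma')}$. When $\sigma=\infty$, we simply use $J\le4Q$.

Thus at most $Q^{g(\mu)+o(1)}$ denominators occur in $[Q,2Q)$. In a bounded range of $t$, each of them contributes $O(Q)$ intervals of length at most $2Q^{-\mu}$. Hence $\dim_HE_\mu\le d(\mu)$. Since $\{\mu_x=\mu\}\subset E_{\mu'}$ for every $\mu'<\mu$, the upper bound follows.

\subsubsection{Proof of the lower bound}
Let $2<\mu\le2\sigma$ be finite. Choose $\mu_n\uparrow\mu$ with $2<\mu_n<\mu$, and $0<s_n<d(\mu_n)$ with $s_n\to d(\mu)$. By Propositions \ref{mtp} and \ref{content}, the set $\bigcap_nU_{\mu_n,n}$ carries a probability measure which vanishes on all sets of dimension less than $d(\mu)$.

Every irrational point of this set has $\mu_x(t)\ge\mu$. The rationals are null for the measure, and so are the sets $E_{\mu+1/n}$, by the upper bound. So the measure is carried by $\{\mu_x=\mu\}$, which therefore has dimension at least $d(\mu)$.

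If $\sigma=\mu=\infty$, the sets $U_{n+2,n}$ are open and dense in $[0,1]$. By Baire's theorem their intersection contains an irrational point, so the level set is not empty. \qed

\subsection{Proof of Theorem \ref{right}}\label{secright}
Almost every $x$ has $\sigma=2$. For such $x$, Theorems \ref{pointwise} and \ref{left} give the statement for $h\le\frac34$ and for $h>1$. For $0<\kappa\le\frac12$, put
$$\omega=\frac\kappa{1-\kappa},\qquad r=\sqrt\omega,\qquad s(\kappa)=\frac{(1-r)^2}{2(1-r+r^2)}=1-\frac1{2-2\sqrt{\kappa(1-\kappa)}} .$$
The substitution $\kappa=2-\frac3{2h}$ turns $s(\kappa)$ into the second line of the theorem. So we must prove that, for almost every $x$,
\begin{equation}\label{goal}
\dim_H\{t:\kappa_x(t)=\kappa\}=s(\kappa)\qquad\text{for all }\kappa\in(0,\tfrac12].
\end{equation}

A \emph{type} is a sequence of nonnegative integers $y_0,u_0,b_1,y_1,u_1,b_2,\dots$ with
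$$y_j\le b_{j+1}+3,\qquad b_{j+1}+u_j\le y_{j+1}+3 .$$
We set $U_j=u_0+\dots+u_{j-1}$. A \emph{chain} of this type is a sequence $P_0,L_1,P_1,L_2,\dots$ of nodes and nodal lines such that $P_{j-1},P_j\in L_j$ and
\begin{gather*}
2^{y_j}\le q(P_j)\le2^{y_j+1},\qquad 2^{b_j}\le|B(L_j)|\le2^{b_j+1},\\
|t(P_{j+1})-t(P_j)|\le4\cdot2^{-(y_j+u_j+b_{j+1})}.
\end{gather*}
Types and chains may be finite. They do not depend on $x$.

Given $P_j$, there are $\lesssim2^{b_{j+1}-y_j}$ choices for $L_{j+1}$. Distinct fractions with denominators at most $2^{y+1}$ are $2^{-2y-2}$-separated. So there are then $\lesssim2^{2y_{j+1}-y_j-u_j-b_{j+1}}$ choices for $P_{j+1}$; this exponent is bounded below, by the definition of a type. Hence, for fixed $P_0$ and a fixed type,
\begin{equation}\label{count}
\begin{split}
\#\{\text{chains ending at }P_j\}&\le C^{j}\,2^{2y_j-U_j},\\
\#\{\text{chains ending at }L_{j+1}\}&\le C^{j+1}\,2^{b_{j+1}+y_j-U_j}.
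\end{split}
\end{equation}
Here and below, $C$ is a constant that may change from line to line. For a given node $P_j$, the set of $x$ with $|\xi(P_j)|\le2^{1-u_j}$ has Lebesgue measure at most $4\cdot2^{-u_j-y_j}$.

\subsubsection{Proof of the upper bound}
Fix $0<\kappa<\frac12$ and $s(\kappa)<s<s'<1$. Let $t$ be a non-nodal point with $\kappa_x(t)>\kappa$. Let $k_0<k_1<\cdots$ be its jumps, starting from a large one. Put $P_j=N_{k_j}$, and let $L_j$ be the line through $P_{j-1}$ and $P_j$. Define $y_j$ and $b_j$ by the inequalities in the definition of a chain, and $u_j$ by $2^{-u_j}\le|\xi(P_j)|<2^{1-u_j}$.

By Lemma \ref{jumps}(2), this gives a type and a chain of this type. Since $\kappa_x(t)>\kappa$ and $k_0$ is large, we also have
\begin{equation}\label{growth}
b_1\ge1,\qquad u_j\ge\omega b_{j+1},\qquad b_{j+1}\ge\big(1+\tfrac\omega2\big)b_j .
\end{equation}
The third inequality follows from $b_{j+1}\ge y_j-3\ge b_j+u_{j-1}-6$. By Lemma \ref{jumps}(2) and \eqref{gap}, $t$ is located at two scales:
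\begin{equation}\label{locate}
|t-t(L_j)|\lesssim2^{-(b_j+y_j+u_j)},\qquad |t-t(P_j)|\lesssim2^{-(y_j+u_j+b_{j+1})}.
\end{equation}

We claim that, for infinitely many $j$, one of the following inequalities holds:
\begin{align}
b_j-U_j&\le s(b_j+y_j+u_j),\label{c1}\\
y_j-U_{j+1}&\le s(y_j+u_j+b_{j+1}).\label{c2}
\end{align}
Suppose that both fail for all large $j$. Adding the reversed inequalities with weights $1-s$ and $s$ eliminates $y_j$:
$$(1-s)^2b_j>U_j+2su_j+s^2b_{j+1}.$$
Put $E=(1-s)^2$, $K=s^2+2s\omega$ and $S_j=b_1+\dots+b_j$. By \eqref{growth}, $Eb_j>\omega S_j+Kb_{j+1}$. Dividing by $S_j$, we get
$$K\frac{S_{j+1}}{S_j}+E\frac{S_{j-1}}{S_j}<E+K-\omega .$$
So $\lambda=\limsup S_{j+1}/S_j$ is finite and at least $1$, and $K\lambda+E/\lambda\le E+K-\omega$. This forces $E>K$ and $\omega\le(\sqrt E-\sqrt K)^2$, that is,
$$r\le1-s-\sqrt{s^2+2sr^2}.$$
The right-hand side decreases in $s$ and equals $r$ at $s=s(\kappa)$. This contradiction proves the claim.

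Now fix $P_0$ and let $x$ vary. To each finite type satisfying \eqref{growth}, we attach a family of intervals in the following two cases.
\begin{itemize}
\item The type ends with $u_j$ and satisfies \eqref{c1}. Put $T=b_j+y_j+u_j$. For each chain ending at $L_j$ with $|\xi(P_{j-1})|\le2^{1-u_{j-1}}$, take the interval of radius $C2^{-T}$ centred at $t(L_j)$.
\item The type ends with $b_{j+1}$ and satisfies \eqref{c2}. Put $T=y_j+u_j+b_{j+1}$. For each chain ending at $P_j$ with $|\xi(P_j)|\le2^{1-u_j}$, take the interval of radius $C2^{-T}$ centred at $t(P_j)$.
\end{itemize}
By \eqref{count}, the integral over $x$ of the number of intervals is at most $C^j2^{b_j-U_j}$ in the first case, and $C^j2^{y_j-U_{j+1}}$ in the second. Both are at most $C^j2^{sT}$.

For given $T$, one has $j=O(\log T)$, and all entries of the type are $O(T)$. So there are $2^{o(T)}$ types. The sum of $|I|^{s'}$ over all the intervals therefore has integral at most
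$$\sum_T2^{o(T)}\,2^{-(s'-s)T}<\infty .$$
For almost every $x$, this sum is finite for each of the countably many $P_0$. By the claim and \eqref{locate}, each point $t$ as above lies in infinitely many intervals attached to some $P_0$. Nodal points are countable, so $\dim_H\{\kappa_x>\kappa\}\le s'$.

We apply this with rational $\kappa,s,s'$. Since $s(\cdot)$ is continuous, we obtain the upper bound in \eqref{goal} for all $\kappa$ at once.

\subsubsection{Proof of the lower bound}
First let $\kappa=\frac12$. We only need the level set to be non-empty. Start with any nodal line $L_1$. Given $L_j$, let $P_j$ be its node above a convergent of $t(L_j)$ with a very large denominator $q$. Let $L_{j+1}$ be the line through $P_j$ of slope $B(L_j)+q$. One has $\frac12\|2qx\|\le|\xi(P_j)|\le|B(L_j)|/q$. Since $\sigma=2$, this gives $|\xi(P_j)|=q^{-1+o(1)}$ if the denominators grow fast enough. Lemma \ref{realise} then applies with $\kappa=\frac12$.

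Now let $\kappa$ range over a compact subinterval $\mathcal I$ of $(0,\frac12)$. Constants may depend on $\mathcal I$. By periodicity, we may assume that $x\in[\frac32,\frac52]$.

\medskip\noindent\textbf{Step 1: the parameters.}
Put $s=s(\kappa)$ and $\lambda=\frac{1-s}{1-s-r}>1$. For a large integer $N$, set $y_0=u_0=0$ and, for $j\ge1$,
$$b_j=\lfloor N\lambda^j\rfloor,\qquad u_j=\lfloor r^2N\lambda^{j+1}\rfloor,\qquad y_j=\lfloor(1-r+r^2)N\lambda^{j+1}\rfloor,$$
and $\gamma_j=y_j-u_j-b_j$. Direct computation gives
$$\gamma_j=s(\lambda-1)N\lambda^j+O(1),\qquad b_{j+1}-y_j=r(1-r)N\lambda^{j+1}+O(1).$$
So this is a type, and both quantities are large. Moreover, $U_{j+1}\le r(1-s)N\lambda^{j+1}$. Together with $(1-r)^2=2s(1-r+r^2)$, this gives
\begin{equation}\label{balance}
\begin{split}
y_j-U_{j+1}&\ge s(y_j+u_j+b_{j+1})-O(1),\\
b_j-U_j&\ge s(b_j+y_j+u_j)-O(1).
\end{split}
\end{equation}
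The second line follows from the first by subtracting $\gamma_j=s(b_{j+1}-b_j)+O(1)$.

\medskip\noindent\textbf{Step 2: a tree of chains.}
The root is $P_0=(0,\frac12)$, for which $\xi(P_0)\in[1,2]$. The children of a node $P_j$ are the nodal lines through it with slope in $[2^{b_{j+1}},2^{b_{j+1}+1}]$. There are $\asymp2^{b_{j+1}-y_j}$ of them.

To a line $L_j$ with coefficients $A,B$, we attach the lattice
$$\Gamma=\big\{\big(2^{-y_j}q,\ 2^{u_j}(q(x-A)-Bp)\big):(p,q)\in\Z^2\big\},$$
of covolume $V\asymp2^{-\gamma_j}$. Let $\varepsilon$ be the supremum norm of a shortest nonzero vector of $\Gamma$. If $\varepsilon<2^{-3\gamma_j/4}$, we call $L_j$ \emph{bad} and give it no children. Otherwise its children are the nodes of $L_j$ given by the primitive points of $\Gamma$ in $[1,2]^2$. They satisfy
$$2^{y_j}\le q(P_j)\le2^{y_j+1},\qquad 2^{-u_j}\le\xi(P_j)\le2^{1-u_j}.$$

Let us count these children. The lattice $n\Gamma$ has $\frac1{n^2V}+O(\frac1{n\varepsilon})$ points in $[1,2]^2$ if $n\le2/\varepsilon$, and none otherwise. Since $\varepsilon^2\le V$, M\"obius inversion gives
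$$\frac6{\pi^2V}+O\Big(\frac1\varepsilon\log\frac2\varepsilon\Big)\asymp2^{\gamma_j}$$
children.

By \eqref{gap}, every path from the root is a chain of our type. Give weight $1$ to the root, and let each vertex share its weight equally among its children. Then
\begin{equation}\label{weights}
w(L_j)\le C^j2^{-(b_j-U_j)},\qquad w(P_j)\le C^j2^{-(y_j-U_{j+1})}.
\end{equation}

\medskip\noindent\textbf{Step 3: bad lines carry little weight.}
Fix a chain ending with $P_{j-1},L_j$. We bound the measure of the set of $x$ for which this chain is in the tree and $L_j$ is bad. Write
$$t(P_{j-1})=\frac{p'}{q'},\qquad \delta=2^{-(y_{j-1}+u_{j-1}+b_j)},\qquad \eta=2^{-u_j-b_j-3\gamma_j/4}.$$
For such $x$, \eqref{gap} gives $\delta/4\le|t(L_j)-p'/q'|\le2\delta$. Since $L_j$ is bad, there is a fraction with
$$q\le2^{y_j-3\gamma_j/4},\qquad |q\,t(L_j)-p|\le\eta .$$
It differs from $p'/q'$, because $\eta<q'\delta/4$. So $1\le|pq'-p'q|\le q'\eta+2qq'\delta$. As $q'\eta\le\frac12$, we get $q\ge1/(4q'\delta)$, and then $|p/q-p'/q'|\le4\delta$.

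For dyadic $R\gtrsim1/(q'\delta)$ one has $R^2\delta\gtrsim1$, so there are $\lesssim R^2\delta$ such fractions with $q\in[R,2R)$. Hence $t(L_j)$ lies in a set, independent of $x$, of measure
$$\lesssim\sum_{R\le2^{y_j-3\gamma_j/4}}R^2\delta\,\frac\eta R\lesssim\delta\,2^{-\gamma_j/2}.$$
The map $x\mapsto t(L_j)$ is affine with slope $1/B(L_j)$. So the set of $x$ under consideration has measure $\lesssim2^{-u_{j-1}-y_{j-1}-\gamma_j/2}$. By \eqref{count} and \eqref{weights}, the total weight of the bad lines of generation $j$ has integral over $x$ at most $C^j2^{-\gamma_j/2}$.

This total weight depends on $\kappa$ only through the integers $b_1,y_1,u_1,\dots,b_j,y_j,u_j$. There are constants $\Lambda\ge\lambda_0>1$ and $c>0$ such that, for all $\kappa\in\mathcal I$, these integers are less than $N\Lambda^{j+1}$ and $\gamma_j\ge cN\lambda_0^j$. So the total weight of all bad lines is bounded, uniformly in $\kappa\in\mathcal I$, by a function $F_N(x)$ with
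$$\int F_N(x)\,dx\le\sum_{j\ge1}\big(N\Lambda^{j+1}\big)^{3j}C^j\,2^{-cN\lambda_0^j/2}\xrightarrow[N\to\infty]{}0 .$$
By Fatou's lemma, for almost every $x$ there is a large $N$ with $F_N(x)\le\frac12$. For these $x$ and $N$, and for every $\kappa\in\mathcal I$, the weights define a measure of mass at least $\frac12$ on the infinite paths of the tree.

\medskip\noindent\textbf{Step 4: conclusion.}
Each infinite path satisfies the assumptions of Lemma \ref{realise}, since $u_j/(u_j+b_{j+1})\to\kappa$. So it converges to a point with $\kappa_x(t)=\kappa$. Let $\nu$ be the image of the measure on paths.

To a vertex $W$ of generation $j\ge1$, attach the interval centred at $t(W)$ of radius
$$R_W=\begin{cases}4\cdot2^{-(b_j+y_j+u_j)}&\text{if }W=L_j,\\ 4\cdot2^{-(y_j+u_j+b_{j+1})}&\text{if }W=P_j.\end{cases}$$
These intervals are nested, by \eqref{gap}. By \eqref{balance} and \eqref{weights}, $w(W)\le C^jR_W^s$.

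The centres of the children of $W$ are $\delta_W$-separated, with $\delta_W\asymp2^{-2y_j}$ if $W=L_j$, and $\delta_W\asymp2^{-u_j-2b_{j+1}}$ if $W=P_j$. In both cases $\delta_W$ is much larger than the radii of the children. Unless $W$ is bad, it has $\asymp R_W/\delta_W$ children.

Let $J$ be an interval of small radius $\rho$, centred at the limit of a path. Choose consecutive vertices $W,W'$ of this path with $R_{W'}\le\rho<R_W$. Among the vertices at the level of $W'$, the interval $J$ meets only children of $W$, and $\lesssim1+\rho/\delta_W$ of them. Hence
$$\nu(J)\lesssim w(W')+w(W)\frac\rho{R_W}\le C^j\rho^s .$$
Since $j=O(\log\log(1/\rho))$, the mass distribution principle gives $\dim_H\{\kappa_x=\kappa\}\ge s$. Exhausting $(0,\frac12)$ by countably many intervals $\mathcal I$ completes the proof of \eqref{goal}. \qed

\end{document}
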